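\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\cqfd{\mbox{ }\nolinebreak\hfill\rule{2.5mm}{2.5mm}\medbreak\par}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\D{\mathcal{D}}
\def\XX{\mathcal{X}}
\def\JJ{\mathcal{J}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{pro}[theo]{\textsc{Proposition}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\numberwithin{equation}{section}

\title{Centered Hardy-Littlewood maximal function on noncompact symmetric spaces of any rank, $p=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract.} We prove that the centered Hardy-Littlewood maximal function is of weak type $(1,1)$, with one absolute constant, on all Riemannian symmetric spaces of noncompact type equipped with the Killing metric. The constant depends neither on the dimension nor on the rank.

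\section{Introduction}

Let $X$ be a complete Riemannian manifold of dimension $n$. Its centered Hardy-Littlewood maximal function is
\[
Mf(x)=\sup_{r>0}\frac1{|B(x,r)|}\int_{B(x,r)}|f(y)|\,dy .
\]

On $\R^n$, Stein showed that $\|M\|_{L^p\to L^p}$ is bounded independently of $n$ for each $p>1$. Stein and Str\"omberg \cite{SS} proved that $\|M\|_{L^1\to L^{1,\infty}}=O(n)$ and asked whether this norm is bounded too. Their estimate was recently improved to $O(\sqrt n\ln n)$ by Spector and Stockdale \cite{SpS}, and to $O(\ln\ln n)$ by Wang, Yu, Zhang, Zhang and Zhao \cite{WY}.

On a symmetric space of noncompact type, balls grow exponentially and covering arguments break down. Nevertheless $M$ is bounded on $L^p$ for $p>1$ (Clerc and Stein \cite{CS}) and is of weak type $(1,1)$ (Str\"omberg \cite{St}), with constants depending on the space. For real hyperbolic spaces, Li and Lohou\'e \cite{LL} obtained the weak type bound $O(n\ln n)$. Li \cite{Li} then proved dimension-free $L^p$ bounds, $p>1$, on real and complex hyperbolic spaces, and conjectured them for harmonic $AN$ groups. These two papers compare the volume of balls with a Green function that depends only on the distance, which is not available in higher rank.

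We obtain a uniform estimate at the endpoint $p=1$ and in every rank.

\begin{theo}\label{TH}
There is an absolute constant $A$ with the following property. Let $X$ be a Riemannian symmetric space of noncompact type, with the metric given by a multiple of the Killing form. Then
\begin{align}\label{main}
|\{Mf>\lambda\}|\le \frac A\lambda\|f\|_1,\qquad \forall f\in L^1(X),\ \lambda>0 .
\end{align}
\end{theo}

{\bf Remark.} 1. By interpolation, $\|M\|_{L^p\to L^p}\le Cp/(p-1)$ on all these spaces, with $C$ absolute.

2. The theorem covers every irreducible space with any invariant metric, such as $\mathrm{SL}(m,\R)/\mathrm{SO}(m)$, and products such as $(\mathbb H^2)^m$. We do not treat products whose factors are rescaled independently.

3. The same proof gives \eqref{main} on $\R^n$ and on harmonic $AN$ groups. It therefore also answers the question of \cite{SS} and the conjecture of \cite{Li}. See \S\ref{S5}.

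\subsection{Main idea of the proof of Theorem \ref{TH}}

Let $f\ge0$. We dominate its ball averages by smooth averages $w(t,x)$, where $t$ is a new parameter for the radius, and prove two facts about $w$.

The first is an energy estimate: $\partial_tw=\dv\JJ$ with
\begin{align}\label{energy}
\iint\frac{|\nabla w|^2+|\JJ|^2}{(1+w)^2}\,dx\,dt\le C\|f\|_1 .
\end{align}
In higher rank the mean curvature of a sphere is not constant, and this puts a drift into the equation for $w$. The drift need not be small compared with $\rho$, where $\rho^2$ is the spectral gap. We show that, up to an integrable error, it is at most $2\theta\rho$ with an absolute $\theta<1$. This is exactly what the gap can absorb.

The second fact is that, in suitable charts, $U=\ln w$ satisfies
\begin{align}\label{three}
U_t(x)\le\max\{U_t(x+h),U_t(x-h)\}+|h|^2,\qquad |h|\le1 .
\end{align}

Estimate \eqref{energy} controls the parabolic capacity of $\{w>1\}$, whereas we need the measure of the projection of a level set onto $X$. Proposition \ref{KEY} shows that under \eqref{three} one can pass from the first to the second with an absolute constant. To prove it, we follow a random branch of the dyadic tree of times. If the capacity seen along the branch fluctuated for too long near one level, a small shift of the Brownian path would raise it much higher. By \eqref{three}, one of the two signs of the shift keeps a fixed proportion of the mass, and this leads to a contradiction.

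Several tools are borrowed. Capacities and their recursions on trees are studied in \cite{Ly,PP}, and the size-biased branch comes from \cite{LPP}. Shifting a path along its own drift to exploit semiconvexity is an idea of Eldan and Lee \cite{EL}; see also \cite{Le}. The majorant in \S\ref{S46} is due to Pierre \cite{Pi}. The spectral gap is already central in \cite{Li}.

\subsection{Organization of the paper}

Section \ref{S2} introduces a capacity on the dyadic tree and bounds it by a parabolic Sobolev norm. Section \ref{S3} proves the maximal inequality under \eqref{three}. Theorem \ref{TH} is proved in Section \ref{S4}, which uses only Proposition \ref{KEY} from the earlier sections. Section \ref{S5} treats $\R^n$ and harmonic $AN$ groups.

\subsection{Notations}

The letters $c,C$ denote positive absolute constants which may vary. We write $f\sim g$ if $cg\le f\le Cg$. The standard Gaussian measure on $\R^n$ is $\gamma$, and $\dv_\gamma\XX=\dv\XX-x\cdot\XX$. The Ornstein-Uhlenbeck process is $dx_s=dB_s-\frac12x_s\,ds$, with filtration $(\mathcal F_s)$ and semigroup $T_s=\exp(\frac s2\dv_\gamma\nabla)$. Recall that $|\nabla T_sg|\le T_s|\nabla g|$.

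\section{A capacity on the dyadic tree}\label{S2}

\subsection{Recalls on flows}

Fix an integer $J\ge1$. For $0\le j\le J$, let $\D_j$ be the set of dyadic subintervals of $[0,1)$ of length $2^{-j}$. The elements of $\D_J$ are the {\em leaves}. Put $s_j=1-2^{-j}$ and $s_*=s_{J+1}$. The {\em edge} of $I\in\D_j$ is $[s_j,s_{j+1}]$. A {\em state} of generation $j$ is a triple $(I,s,x)$ with $I\in\D_j$, $s$ in its edge, and $x\in\R^n$.

Let $\eta>0$ be small, and give each leaf a Borel function $G_I(s_*,\cdot):\R^n\to[\eta,1]$. We define $G$ and
\[
F=\frac{G}{(1+\sqrt G)^2}
\]
at all states by two rules:
\[
F_I(s,\cdot)=T_{s_{j+1}-s}F_I(s_{j+1},\cdot),\qquad G_I=G_{I'}+G_{I''}\ \text{ at }s=s_{j+1},
\]
where $I',I''$ are the children of $I\in\D_j$. Then $\eta\le G\le2^J$, and $G$ increases with the data.

Start the process $x_s$ from a state. A {\em flow} assigns a bounded random variable $m_I\ge0$ to each leaf below that state. For any $I$ below it, $m_I(s)$ denotes the conditional expectation, given $\mathcal F_s$, of the sum over the leaves contained in $I$. The {\em energy} of the flow is
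\[
\E\Big[\sum_{\text{leaves}}m_I^{3/2}F_I^{-1/2}+\sum_{\text{other }I}\big(m_I^{3/2}-m_{I'}^{3/2}-m_{I''}^{3/2}\big)\Big],
\]
each term being evaluated at the end of the edge of $I$.

\begin{lem}\label{flow}
{\rm(i)} The least energy of a flow with initial value $a$ is $a^{3/2}F^{-1/2}$, with $F$ evaluated at the initial state. For $a=F$, the minimizer satisfies $c(\eta,J)\le m\le F\le1$ on every edge.

{\rm(ii)} If $G\le\max(G^1,G^2)$ at time $s_*$, then $F\le8\max(F^1,F^2)$ at every state.
\end{lem}

{\bf Proof.} We prove (i) by induction from the leaves. On an edge, H\"older's inequality gives $\E[m^{3/2}F^{-1/2}]\ge(\E m)^{3/2}(\E F)^{-1/2}$, with equality when $m$ is proportional to $F$. Since $F^{-1/2}=1+G^{-1/2}$, the quantity to minimize at a branching point is
\[
m_I^{3/2}+m_{I'}^{3/2}G_{I'}^{-1/2}+m_{I''}^{3/2}G_{I''}^{-1/2}.
\]
Its minimum $m_I^{3/2}(1+G_I^{-1/2})$ is attained by dividing $m_I$ in proportion to $G$. This multiplies $m/F$ by $(1+\sqrt{G_{I'}})^2/(1+\sqrt{G_I})^2\le1$, and (i) follows.

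For (ii), take the minimizer with $a=1$. Split it into two flows according to whether $G\le G^1$ at the leaf. The function $(p+q)^{3/2}-p^{3/2}-q^{3/2}$ increases in $p$ and $q$, so the $i$-th part has energy at most $F^{-1/2}$ for the data $G^i$. One part has initial value at least $1/2$, and we apply (i) to it. \cqfd

\subsection{An upper estimate of the capacity}

For $z\in L^2([0,1];H^1(\gamma))$ satisfying $\partial_tz=\dv_\gamma\XX+e$, put
\[
[z]^2=\int_0^1\!\!\int\big(|\nabla z|^2+|\XX|^2+e^2\big)\,d\gamma\,dt .
\]
If this is finite, $t\mapsto z_t$ is continuous in $L^2(\gamma)$.

\begin{lem}\label{cap}
Suppose that $\iint z\,d\gamma\,dt\le1/2$. Choose $t_I\in I$ for each leaf. Take $G_I=1$ on $\{z_{t_I}\ge1\}$ and $G_I=\eta$ elsewhere. Then $\mathfrak m=\int F_{[0,1)}(0,x)\,d\gamma(x)$ satisfies
\[
\limsup_{\eta\to0}\mathfrak m\le C[z]^2+C2^{-J}\sum_{I\in\D_J}\|\nabla z_{t_I}\|_2^2 .
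\]
\end{lem}

{\bf Proof.} Let $x_0$ have law $\gamma$, and take the minimizing flow with initial value $F$. Its mean initial value and its energy both equal $\mathfrak m$. Write $dm_I=\sigma_I\cdot dB$, and let $\bar m_I,\bar\sigma_I$ be the conditional expectations given $x_s$. Below, $\sum\iint$ means summation over $I$ and integration over its edge and against $\gamma$.

It\^o's formula for $m^{3/2}$ gives $\frac38\sum_I\E\int|\sigma_I|^2m_I^{-1/2}ds\le\mathfrak m$. By Jensen's inequality the same bound holds for $\bar\sigma,\bar m$. On each edge,
\[
\partial_s\bar m=\tfrac12\dv_\gamma\nabla\bar m-\dv_\gamma\bar\sigma .
\]
Test this equation with $\bar m^{1/2}$ and sum over the edges. The boundary terms at branching points have the favorable sign, since $(p+q)^{3/2}\ge p^{3/2}+q^{3/2}$. Using also $\bar m\le1$, we get
\begin{align}\label{fisher}
\sum\iint\big(|\bar\sigma|^2+|\nabla\bar m|^2+\bar m^2\big)\bar m^{-1/2}\le C\mathfrak m .
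\end{align}

Put $z_I=z_{t_I}$ for leaves, and otherwise let $z_I$ be the average of $z_t$ over $I$. Let $\hat I$ be the parent of $I$, the root being its own parent. Let $z_I^s$ move affinely from $z_{\hat I}$ to $z_I$ along the edge of $I$. By It\^o's formula,
\begin{align*}
\E\sum_{\text{leaves}}m_Iz_{t_I}(x_{s_*})&=\int F_{[0,1)}(0,\cdot)\,T_{s_*}z_{[0,1)}\,d\gamma\\
&\quad+\sum\iint\big(\bar\sigma_I\cdot\nabla T_{s_*-s}z_I^s+\bar m_IT_{s_*-s}\partial_sz_I^s\big).
\end{align*}
The left side is at least $\mathfrak m-o(1)$, because $m_I\le\eta$ where $z_{t_I}<1$. By the Poincar\'e inequality, the first term on the right is at most $\mathfrak m/2+\sqrt{\mathfrak m}\,[z]$.

For $t$ in a leaf $I$, set $g_t=|\nabla z_t|+|\XX_t|+|e_t|+|\nabla z_{t_I}|$. Let $g_I$ denote the average of $g$ over $I$. Then $|\nabla z_I^s|\le2g_{\hat I}$, and $\partial_sz_I^s=\dv_\gamma\XX_I+e_I$ with $|\XX_I|+|e_I|\le4g_{\hat I}$. Integrating by parts and using \eqref{fisher}, we bound the last term by $C\sqrt{\mathfrak m\mathcal S}$, where
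\[
\mathcal S=\sum\iint\bar m_I^{1/2}\,(T_{s_*-s}g_{\hat I})^2 .
\]
It remains to prove that $\mathcal S\le C\|g\|_2^2$.

The generations $0$ and $J$ are handled by $\bar m\le1$. Let $E_i$ be averaging in $t$ over the intervals of $\D_i$. Let $\Pi_i$ be $E_i$ followed by projection onto polynomials of degree at most $2^i$ in $x$, and put $\Pi_{-1}=0$. Then $g$ is the orthogonal sum of the $g^i=(\Pi_i-\Pi_{i-1})g$. Fix $0<j<J$ and $s\in[s_j,s_{j+1}]$, and put $\varphi=E_{j-1}T_{s_*-s}g^i$. We claim that
\begin{align}\label{offdiag}
2^{-j}\sum_{I\in\D_j}\int\bar m_I^{1/2}\varphi_I^2\,d\gamma\le C2^{-|i-j|/4}\|g^i\|_2^2 .
\end{align}
For $i\ge j$, this holds because $\varphi$ involves only Hermite degrees above $2^{i-1}$ and $s_*-s\ge2^{-j-2}$.

For $i<j$, let $k=\lceil(i+j)/2\rceil$. Then $\E|\varphi_I(x_s)-\varphi_I(x_{s_k})|^2\le2^{i-k}\|\varphi_I\|_2^2$. Moreover, $\varphi$ is constant in $t$ on each $I^*\in\D_k$, and $\E[\sum_{I\subset I^*}m_I(s)\mid\mathcal F_{s_k}]=m_{I^*}(s_k)\le1$. Hence
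\[
2^{-j}\sum_{I\in\D_j}\E\big[m_I(s)\varphi_I(x_s)^2\big]\le2\big(2^{i-k}+2^{k-j}\big)\|\varphi\|_2^2 ,
\]
and \eqref{offdiag} follows by the Cauchy-Schwarz inequality. Finally,
\[
\mathcal S\le C\|g\|_2^2+C\sum_j\Big(\sum_i2^{-|i-j|/8}\|g^i\|_2\Big)^2\le C\|g\|_2^2 .
\]
\cqfd

\section{An important maximal inequality}\label{S3}

\begin{pro}\label{KEY}
Let $U$ be continuous on $[0,1]\times\R^n$ and satisfy \eqref{three}. Suppose that $\iint z^i\,d\gamma\,dt\le1/2$ for $i=1,2$, and that $\max(z^1,z^2)\ge1$ almost everywhere on $\{U>0\}$. Then
\[
\gamma\Big\{\sup_{0\le t\le1}U_t>2\Big\}\le C\big([z^1]^2+[z^2]^2\big).
\]
\end{pro}

In each leaf choose $t_I$ such that $\max(z^1_{t_I},z^2_{t_I})\ge1$ a.e.\ on $\{U_{t_I}>0\}$, and such that $\sum_i\|\nabla z^i_{t_I}\|_2^2$ does not exceed its average over $I$. Let $G^y,F^y$ come from the data equal to $1$ on $\{U_{t_I}>y\}$ and to $\eta$ elsewhere.

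Translating $x$ by $h$ at time $s$ amounts to translating the data by $e^{-(s_*-s)/2}h$. So \eqref{three} and Lemma \ref{flow}(ii) give
\begin{align}\label{threeF}
F^{y+\delta}_I(s,x)\le8\max_\pm F^y_I(s,x\pm h),\qquad|h|^2\le\delta\le1 .
\end{align}

\subsection{The size-biased branch}

Fix $j$ and $y$, and write $\delta=2^{-j}$, $G=G^y$, $F=F^y$. All states below have generation at least $j$, so the remaining time is at most $\delta$. Integrals in time start at the initial state.

Put $\ell=\ln G$ and $Z=\nabla\ell$. Since $F$ is a martingale on each edge,
\[
dG=G\,Z\cdot dB+G\,d\Gamma,\qquad \Gamma=\frac34\int\frac{\sqrt G}{1+\sqrt G}\,|Z|^2ds .
\]
Thus $m=Ge^{-\Gamma}$ is a flow. If $G_0$ is its initial value, define a probability $Q$ on pairs (branch, path) by
\[
\E_QH=G_0^{-1}\,\E\sum_{\text{branches}}m(s_*)H .
\]
Under $Q$, the state is a Markov process, $\tilde B=B-\int Z\,ds$ is a Brownian motion, and the child $I'$ is chosen with probability $G_{I'}/G_I$. On edges, $d\ell$ is $Z\cdot d\tilde B$ plus a drift at most $\frac54|Z|^2ds$. At branching points $\ell$ jumps {\em downward}.

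Let $\epsilon_0$ be a small absolute constant. Let $\zeta$ be the first time at which
\begin{align}\label{stop}
G\ge\epsilon_0\qquad\text{or}\qquad F^{y+\delta}\le F/4,
\end{align}
with $\zeta=s_*$ if there is none. For $d>0$, define the occupation time
\[
A_d(s)=\int^s\one_{\{\ell\ge-d\}}|Z|^2 .
\]

\subsection{Estimate for the occupation time}

\begin{lem}\label{occ}
If $\epsilon_0$ is small enough, then from every initial state
\[
\E_QA_d(\zeta)\le e^{\sqrt d}\quad(d>0),\qquad \E_Qe^{\Gamma(\zeta)}\le10/9 .
\]
\end{lem}

{\bf Proof.} For large $d$ put
\[
b=0.64\,d,\qquad R=e^{0.19\sqrt d},\qquad \bar A=\int\min\big(1,e^{(\ell+1.41d)/2}\big)|Z|^2ds .
\]
Let $\tau_a=\inf\{s:A_d(s)>a\}$, and consider the event
\[
\Omega=\big\{\tau_{10R}<\zeta,\quad A_b(\tau_{10R})\le1,\quad\bar A(\tau_{d^3})<R\big\}.
\]
In Steps 1--3 we show that there is an absolute $c_0>0$ such that, for large $d$,
\begin{align}\label{claim}
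Q(\Omega^c)\ge c_0\quad\text{from every state with }\ell<-b .
\end{align}
For this we may assume $Q(\Omega)\ge0.9$.

{\em Step 1: the shift.} Choose $\varphi$ on $[0,d^3]$, vanishing at both ends, with $|\varphi|\le0.4d$ and $|\varphi'|\le Cd^{-2}$. We require that it equal $0.4d$ on one interval of length $d^3/4$ and $-0.4d$ on another. Put
\[
v=\varphi'(A_d)\one_{\{\ell\ge-d\}}Z
\]
up to a time $\tau$, and $v=0$ afterwards. Here $\tau$ is the first of $\tau_{d^3}$, $\zeta$, and the times when
\[
\bar A=R,\qquad \ell=-0.6d,\qquad\Big|\int v\cdot d\tilde B\Big|=1 .
\]
We have $|v|\le|Z|$ and $\int|v|^2\le C/d$, so the last possibility has probability $O(1/d)$. For $\ell$ to rise from $-b$ to $-0.6d$ while $A_b\le1$, the martingale $\int\one_{\{\ell\ge-b\}}Z\cdot d\tilde B$ must oscillate by $0.04d-5/4$. This also has probability $O(1/d)$. Therefore $Q(\tau=\tau_{d^3}<\zeta)\ge0.8$.

Let $h_s=\int^se^{-(s-s')/2}v_{s'}\,ds'$, so that $|h|^2\le\delta$. The process $x'=x+h$ is the Ornstein-Uhlenbeck process driven by $B+\int v$. From now on, primes denote quantities computed along $x'$, on the same branch.

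Before $\zeta$ we have $F^{y+\delta}>F/4\ge G/8$, and we can apply \eqref{threeF}. Replacing $\varphi$ by $-\varphi$ if necessary, which does not change $\tau$, we obtain
\begin{align}\label{sign}
Q\big(\tau=\tau_{d^3}<\zeta,\ G'(\tau)\ge G(\tau)/64\big)\ge0.4 .
\end{align}

{\em Step 2: the likelihood ratio.} Set
\[
S=\int v\cdot dB+\frac12\int|v|^2ds,\qquad\Lambda=\frac{m'}{me^S}.
\]
Up to $\tau$ we have $|S-\varphi(A_d)|\le2$, since $\int v\cdot Z\,ds=\varphi(A_d)$. Girsanov's theorem, applied on each fixed branch, gives
\begin{align}\label{girs}
\E_Q[\Lambda(s_*)H']=\E_QH
\end{align}
for all nonnegative functionals $H$. On edges, $d\Lambda=\Lambda(Z'-Z-v)\cdot d\tilde B$. At branching points $\Lambda$ is multiplied by a factor of conditional mean one. So $\Lambda$ is a positive $Q$-martingale starting from $1$. Doob's inequality and It\^o's formula yield
\begin{align}\label{hell}
\E_Q\sup\sqrt\Lambda\le2,\qquad\E_Q\int\sqrt\Lambda\,|Z'-Z-v|^2ds\le8 .
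\end{align}

Up to $\tau$ we have $\ell\le-0.6d$ and $\bar A\le R$. Hence
\[
\Gamma\le\int\sqrt G\,|Z|^2\le Re^{-0.3d},\qquad\sqrt{me^S}\le e^{0.2d+1}\sqrt G\le e^{1-0.1d}.
\]
Also,
\[
1-e^{-\Gamma'(\tau)/2}\le\frac12\int^\tau\sqrt{m'}\,|Z'|^2\le\int^\tau\sqrt{\Lambda me^S}\,\big(4|Z|^2+|Z'-Z-v|^2\big).
\]
By \eqref{hell}, the right side has expectation at most $CRe^{-0.1d}$. So $\Gamma'(\tau)\le1$ outside an event of probability $o(1)$. As $\varphi(d^3)=0$, it follows from \eqref{sign} that with probability at least $1/3$,
\[
\tau=\tau_{d^3},\qquad\Gamma'(\tau)\le1,\qquad\Lambda(\tau)\ge c_1:=e^{-3}/64 .
\]

{\em Step 3: the shifted path is not in $\Omega$.} The probability that $\Lambda$ exceeds $L$ is at most $1/L$. The probability that it falls below $1/L$ and later returns to $c_1$ is at most $1/(c_1L)$. Take $L$ a large absolute constant and use \eqref{hell}. We find an event $\mathcal H$, determined at time $\tau$ and of probability at least $1/4$, on which in addition
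\[
|\ln\Lambda|\le C\ \text{ up to }\tau,\qquad\int^\tau|Z'-Z-v|^2\le C .
\]
On $\mathcal H$ and up to $\tau$,
\[
\ell'=\ell+S+\ln\Lambda+\Gamma'-\Gamma=\ell+\varphi(A_d)+O(1).
\]
While $\varphi(A_d)=0.4d$ and $\ell\ge-d$, we thus have $\ell'\ge-b$ and $v=0$. On the other hand, $\ell'\ge-d$ implies $\ell\ge-1.41d$. Consequently
\[
A_b'(\tau)\ge d^3/8-C>1,\qquad A_d'(\tau)\le8R+C<10R .
\]
So the shifted path is not in $\Omega$. By \eqref{girs}, $Q(\Omega^c)\ge\E_Q[\Lambda(\tau);\mathcal H]\ge c_1/4$. This proves \eqref{claim}.

{\em Step 4: averaging over the starting time.} Fix any initial state and put $N(d)=\E_QA_d(\zeta)$. This function is bounded, because $\eta\le G\le2^J$ and $F$ is a bounded martingale on each edge. It vanishes for $d\le\ln(1/\epsilon_0)$.

Suppose that $a_0=\sup_dN(d)e^{-\sqrt d}>1$, and choose $d$ with $N(d)\ge\frac12a_0e^{\sqrt d}$. Then $d>\ln(1/\epsilon_0)$ is large. The measure $\one_{\{\tau_a<\zeta\}}\,da\,dQ$, $a\ge0$, has mass $N(d)$. Call a pair ($a$, path) {\em bad} if $\ell(\tau_a)\ge-b$, or if the path restarted at $\tau_a$ is not in $\Omega$. By \eqref{claim} and the strong Markov property, the bad pairs have mass at least $c_0N(d)$.

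We now bound this mass from above. The pairs with $\ell(\tau_a)\ge-b$ have mass $N(b)$. Those with $\tau_{a+10R}\ge\zeta$ have mass at most $10R$. A given time belongs to $[\tau_a,\tau_{a+L}]$ only for a set of $a$ of length at most $L$. By Markov's inequality, the two remaining conditions in $\Omega$ therefore fail on sets of mass at most $10RN(b)$ and $d^3\E_Q\bar A(\zeta)/R$. Finally,
\[
\E_Q\bar A(\zeta)=\frac12\int_0^\infty e^{-q/2}N(1.41d+q)\,dq\le Ca_0e^{\sqrt{1.41d}} .
\]
Since $\sqrt{0.64}=0.8$ and $\sqrt{1.41}<1.188$, we arrive at
\[
\tfrac12c_0e^{\sqrt d}\le Ce^{0.99\sqrt d}+Cd^3e^{0.998\sqrt d}.
\]
This is false for large $d$. Hence $a_0\le1$, which is the first assertion.

It follows that, from every state,
\[
\E_Q\Gamma(\zeta)\le\frac12\int_{\ln(1/\epsilon_0)}^\infty e^{-q/2+\sqrt q}\,dq\le\frac1{10}
\]
if $\epsilon_0$ is small. The Markov property then gives $\E_Q\Gamma(\zeta)^k\le k!\,10^{-k}$ (Khas'minskii's lemma), and the second assertion follows. \cqfd

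\subsection{Proof of Proposition \ref{KEY}}

Let $P_I(s,x)$ be the probability, given $x_s=x$, that $U_{t_{I'}}(x_{s_*})>2$ for some leaf $I'\subset I$. Put $K=2/\epsilon_0$ and $y_j=2-2^{1-j}$. Note that $\min(1,KG)\le2KF$ for all values of $G$. We prove by downward induction on $j$ that
\begin{align}\label{induct}
P\le KG^{y_j}\quad\text{at all states of generation at least }j .
\end{align}

Take $y=y_j$, so that $y+\delta=y_{j+1}$. The inequality $P\le\min(1,KG^{y+\delta})$ holds at time $s_*$. By induction it holds in the generations after $j$, and hence at the ends of the edges of generation $j$. Since $P$ and $F^{y+\delta}$ are martingales on edges, $P\le2KF^{y+\delta}$ at every state of generation at least $j$.

Now stop each branch at $\zeta$. If either condition in \eqref{stop} holds there, then $P\le KG/2$. If neither holds, we are at the end of a leaf with $G<1$, and $P=0$. Summing over the distinct stopping states and using Lemma \ref{occ}, we get at the initial state
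\[
P\le\frac K2\,\E\sum_{\text{stopping states}}G=\frac K2\,G_0\,\E_Qe^{\Gamma(\zeta)}\le KG_0 .
\]
This proves \eqref{induct}. For $j=0$ it gives
\[
\gamma\Big\{\max_IU_{t_I}>2\Big\}\le2K\int F^0_{[0,1)}(0,x)\,d\gamma(x).
\]
Apply Lemma \ref{flow}(ii) and then Lemma \ref{cap} to $z^1$ and $z^2$. Let $\eta\to0$, and finally $J\to\infty$. \cqfd

\section{The case of symmetric spaces}\label{S4}

There are finitely many spaces in each dimension, up to scaling, and $M$ is of weak type $(1,1)$ on each of them \cite{St}. We may therefore assume that $n$ exceeds a large absolute constant.

\subsection{Recalls on $X$ and estimates of ball volume}

We refer to \cite{He} for the following facts. Let $\mathfrak a$ be a maximal flat of dimension $l$, and $\mathfrak a^+$ a Weyl chamber. The positive roots $\alpha$ have multiplicities $m_\alpha$, with $\sum m_\alpha=n-l\ge n/2$. The polar density on $\mathfrak a^+$ is a multiple of the log-concave function $\mathcal A(H)=\prod(\sinh\alpha(H))^{m_\alpha}$. The Ricci curvature is a constant $-\kappa$, so sectional curvatures lie in $[-\kappa,0]$. We have
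\begin{align}\label{roots}
\sum m_\alpha\alpha(H)^2=\kappa|H|^2,\qquad 2\rho:=\Big|\sum m_\alpha\alpha\Big|=\max_{|H|=1}\sum m_\alpha|\alpha(H)| .
\end{align}
The bottom of the spectrum of $-\Delta$ is $\rho^2$. The volume $V(r)$ of a ball has exponential growth rate $2\rho$.

On an irreducible factor, all roots have comparable lengths and $\kappa l=\sum m_\alpha|\alpha|^2$. Averaging over $|H|=1$ in \eqref{roots} gives $\rho\ge cl^{-1/2}\sum m_\alpha|\alpha|$. Squaring and adding over the factors, we get
\begin{align}\label{gap}
n\kappa\le C\rho^2 .
\end{align}

Let $u$ be the distance to a fixed point, and put
\[
D=\Delta(u^2/2)-n=\sum m_\alpha\big(\alpha(H)\coth\alpha(H)-1\big).
\]
This is a convex function of $H$, with $0\le D\le2\rho u$. Let $\bar D(r)$ be its mean over the sphere $S_r$. Define
\[
\beta(r)=\frac{V'(r)}{V(r)},\qquad\nu(r)=r\beta(r),\qquad\tau(r)=\frac r{\beta(r)},\qquad\omega=\frac{r\nu'}\nu=n+\bar D-\nu .
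\]
By Pr\'ekopa's theorem $V$ is log-concave, so $\beta$ decreases to $2\rho$. The function $\ln V$ is convex in $\ln r$, because $\ln\sinh$ is, so $\nu$ increases. By the divergence theorem, $\nu$ is the mean of $n+D$ over the ball. Thus
\begin{align}\label{vol}
\max(n,2\rho r)\le\nu\le n+2\rho r,\qquad0\le\omega\le\min(1,2\rho r).
\end{align}

\subsection{Estimate for the oscillation of the mean curvature}

\begin{lem}\label{tang}
There is an absolute $\theta_0<1$ such that each sphere $S_r$ carries an isotropy-invariant tangent field $Y_r$ with $\dv Y_r=D-\bar D(r)$ and
\[
\frac1{|S_r|}\int_{S_r}\Big(\frac{|Y_r|}{\tau(r)}-2\theta_0\rho\Big)_+^2\le C\rho^2e^{-c\nu(r)} .
\]
\end{lem}

{\bf Proof.} In rank one take $Y_r=0$. Assume $l\ge2$. For $x\ge0$ we have $0\le(x\coth x)'\le\min(1,x)$. So \eqref{roots} and convexity give
\[
|\nabla D|\le2\rho,\qquad|\nabla D|^2\le\kappa u\,\partial_uD,\qquad u\,\partial_uD\ge D .
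\]
For $0<c_2\le1/4$, let $\mathcal B=\{n-2+D<(1-c_2)\nu\}\subset S_r$.

We first bound the tangential gradient $\nabla_TD$ off $\mathcal B$. If $\rho r\ge n$, then $D\ge\rho r/2$ there, so $\partial_uD\ge\rho/2$. If $\rho r\le n$, then $\kappa r\le C\rho$ by \eqref{gap}, so either $|\nabla D|\le\rho$ or $\partial_uD\ge c\rho$. In all cases $|\nabla_TD|\le2(1-c)\rho$, with $c$ independent of $c_2$. We can thus fix $c_2$ and $\theta_0<1$ so that
\begin{align}\label{strict}
|\nabla_TD|\le2\theta_0\rho\,\tau\,\mathcal R\quad\text{off }\mathcal B,\qquad\text{where }\mathcal R=\frac{n-2+D}{r^2}.
\end{align}

Next we show that $|\mathcal B|\le Ce^{-c\nu}|S_r|$. Let $\pi$ be the probability on $\mathfrak a^+$ proportional to $e^{-|H|^2/2\tau}\mathcal A(H)\,dH$. From $V(u)\le V(r)e^{\beta(r)(u-r)}$ we get
\[
\int_0^\infty e^{-u^2/2\tau}\,dV(u)\le C\sqrt\nu\,V(r)e^{-r^2/2\tau}.
\]
So the normalized volume of the ball is at most $C\sqrt\nu\,\pi$. The measure $\pi$ is more log-concave than a Gaussian of variance $\tau$, and $\tau|\nabla D|^2\le\tau\beta^2=\nu$. By Gaussian concentration \cite{BGL}, the proportion of the ball where $|D-\int D\,d\pi|\ge s$ is at most $C\sqrt\nu e^{-s^2/2\nu}$.

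The mean of $n+D$ on the ball is $\nu$. Hence $n-2+D<(1-c_2)\nu$ on a proportion at most $Ce^{-c\nu}$ of the ball. This set contains the inward radial segments of length $1/\beta$ issued from $\mathcal B$. Along them the mean curvature is at most $3\beta$, so they fill a volume at least $c|\mathcal B|/\beta=cV(r)|\mathcal B|/|S_r|$. The bound on $|\mathcal B|$ follows.

Let $\psi$ be an invariant solution of $\Delta_{S_r}\psi=D-\bar D(r)$, and put $Y_r=\nabla\psi$, $q=|Y_r|$. On invariant functions, $\Delta_{S_r}$ is the Laplacian of $\{|H|=r\}\cap\mathfrak a^+$ with weight $\mathcal A$. Since $\ln\mathcal A$ is concave, its Bakry-\'Emery curvature is at least
\[
r^{-2}\big(l-2+H\cdot\nabla\ln\mathcal A\big)=\mathcal R .
\]
Bochner's formula and Kato's inequality give $\Delta_{S_r}q\ge\mathcal Rq-|\nabla_TD|$ on $\{q>0\}$, first at regular points and then by continuity. Multiply by $(q-q_0)_+$, where $q_0=2\theta_0\rho\tau$, and integrate. By \eqref{strict},
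\[
\int_{S_r}\mathcal R\,(q-q_0)_+^2\le2\rho\int_{\mathcal B}(q-q_0)_+ .
\]
As $\mathcal R\ge r^{-2}=(\tau\nu)^{-1}$, we obtain $\int(q-q_0)_+^2\le4\rho^2\tau^2\nu^2|\mathcal B|$, which proves the lemma. \cqfd

\subsection{Smooth averages and their equation}

We use the time $t=\int_0^rdu/\beta(u)$. Then $t\le\tau$ and $\tau\partial_t=r\partial_r$. Unless an argument is shown, $\beta,\nu,\tau,\omega$ are evaluated at $r$. Put
\[
u_*=2r+\rho^{-1},\qquad a(u)=\min(u,u_*),\qquad\xi(u)=\frac1\tau\int_r^ua(u')\,du' .
\]
Note that $|\xi|\ge\frac12\beta|u-r|$.

Fix $\chi_*\sim(1+|\xi|)^{-20}$ with Fourier transform supported in $[-1,1]$; convolving the right side with a suitable nonnegative Schwartz function produces one. For a small $\varepsilon$, to be fixed later, put $\chi_0(\xi)=\chi_*(\varepsilon\xi)$. A {\em profile} is a real function $\chi$ with Fourier support in $[-\varepsilon,\varepsilon]$ and $\|\chi\|:=\sup|\chi|/\chi_0<\infty$. Let $\chi^\sharp(\xi)=\int_0^\infty e^{-s}\chi(\xi+s)\,ds$. Writing $\chi$ as its convolution with a dilated Schwartz function, and using $\chi^\sharp-\chi=(\chi')^\sharp$, we see that
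\begin{align}\label{bern}
\|\chi'\|+\|\chi^\sharp-\chi\|\le C\varepsilon\|\chi\| .
\end{align}

Define the radial kernels
\[
k_\chi=e^{-\xi}\chi(\xi)\Big/\int_Xe^{-\xi}\chi_0(\xi).
\]
Call $\chi$ {\em admissible} if $\|\chi-\chi_0\|\le1/2$. In that case $\lambda_\chi=\int k_\chi\in[1/2,3/2]$.

\begin{lem}\label{eq}
The ball kernel satisfies $\one_{\{u<r\}}/V(r)\le C_\varepsilon k_{\chi_0}$. There is an absolute $\theta<1$ such that, for admissible $\chi$, the kernel $k=k_\chi/\lambda_\chi$ satisfies
\[
\partial_tk=\lambda_\chi^{-1}\Delta k_{\chi^\sharp}+\dv(kb),\qquad\int_0^\infty\!\!\int_Xk\,(|b|-2\theta\rho)_+^2\,dx\,dt\le C_\varepsilon .
\]
\end{lem}

{\bf Proof.} Put $W(u)=e^{-\xi}V(u)/V(r)$. Since $(\ln W)'=\beta(u)-a(u)/\tau$, this function increases up to $u=r$ and decreases afterwards. For $u\ge r$ and $q\ge2$, we have $\xi'\ge\beta$, and so
\begin{align}\label{tail}
\int_u^\infty\frac{\beta(u')W(u')}{(1+|\xi(u')|)^q}\,du'\le C\,\frac{\beta(u)W(u)}{\beta\,(1+|\xi(u)|)^{q-1}} .
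\end{align}
The same bound holds for $\int_0^u$ when $u\le r$. Indeed, on $[r/2,r]$ we have $\beta(u')\le2\beta$ and $\xi'\ge\beta/2$, while on $(0,r/2]$ we have $\beta(u')W\le2W'$.

Taking $u=r$ shows that $\int e^{-\xi}\chi_0\le C_\varepsilon V(r)$. By \eqref{bern}, $e^{-\xi}\chi_0(\xi)$ decreases in $\xi$, so it is at least $c$ on the ball. This proves the first assertion. It also shows that the radial density $p=V'(u)k$ is comparable to $\beta(u)W(1+|\xi|)^{-20}$, with constants depending on $\varepsilon$, and that
\begin{align}\label{mom}
\int k\,(1+|\xi|)^6\le C_\varepsilon .
\end{align}

Write $g=e^{-\xi}\chi$. We have $ka\nabla u=-\tau\lambda_\chi^{-1}\nabla k_{\chi^\sharp}$. A direct calculation, in which $\int k=1$ determines the constant, gives
\[
\tau\partial_tk+\dv(ka\nabla u)=k\Big[\frac au\big(D-\bar D(u)\big)+e(u)-\int ke\Big],
\]
where
\[
e=\frac{g'}g\Big(r\partial_r\xi+\frac{a^2}\tau\Big)+a'+\frac au\big(n-1+\bar D(u)\big)-\nu
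\]
and $r\partial_r\xi=(\omega-2)\xi-\nu+2r(u-u_*)_+/\tau$. We claim that
\begin{align}\label{err}
|e|\le C\min(1,\rho r)(1+|\xi|)^2 .
\end{align}
For $u<u_*$, the formula reduces to $e=(g'/g)\omega\xi+\nu(u)-\nu+\omega(u)$. Here \eqref{err} follows from \eqref{vol} and $|\nu(u)-\nu|\le\beta|u-r|\le2|\xi|$. For $u>u_*$ we have $\xi\ge\frac38uu_*/\tau$. So every term of $e$ is $O(\xi)$, and $\xi\ge c/(\rho r)$.

The required equation holds with
\[
b=\frac a{u\tau}Y_u+\frac1{\tau p(u)}\Big(\int_0^up\,\big(e-\textstyle\int ke\big)\Big)\nabla u .
\]
The integral over $(0,u)$ is minus the integral over $(u,\infty)$. By \eqref{tail} and \eqref{err}, the radial part of $b$ is therefore at most $C_\varepsilon r^{-1}\min(1,\rho r)(1+|\xi|)^3$.

For the tangential part, fix $c_3\le1/2$ with $\theta:=(1+c_3)^2\theta_0<1$. If $|u-r|\le c_3r$, then $\tau(u)\le(1+c_3)^2\tau$ and $\nu(u)\ge\nu/2$. Otherwise $|\xi|\ge c\nu$ and $\tau(u)\le C(1+|\xi|)^2\tau$. In both cases, by Lemma \ref{tang}, the excess of the tangential part over $2\theta\rho$ has mean square at most $C\rho^2\nu^{-2}(1+|\xi|)^6$ on $S_u$.

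By \eqref{mom} and \eqref{vol}, the integral in the statement is at most
\[
C_\varepsilon\int_0^\infty\Big(\frac{\rho^2}{\nu^2}+\frac{\min(1,\rho r)^2}{r^2}\Big)\frac{r\,dr}\nu\le C_\varepsilon .
\]
\cqfd

\subsection{The energy estimate}

Let $f\ge0$ be continuous, compactly supported and not identically zero. Put $w_\chi(t,x)=\int k_\chi(d(x,y))f(y)\,dy$. We work on a compact interval of positive times, and no constant will depend on it.

\begin{pro}\label{en}
For a suitable absolute $\varepsilon$, the function $w=w_{\chi_0}$ satisfies $\partial_tw=\dv\JJ$ and \eqref{energy}.
\end{pro}

{\bf Proof.} Put $\psi(s)=1/\cosh(\varepsilon\ln s)$ and
\[
\mathcal N^2=\sup_{\|\chi\|\le1}\iint\psi(w_{\chi_0})\frac{|\nabla w_\chi|^2}{w_{\chi_0}} .
\]
This is finite, by the Cauchy-Schwarz inequality and $|\nabla k_\chi|\le Ck_{\chi_0}a/\tau$.

Let $\chi$ be admissible and $w=w_\chi/\lambda_\chi$, so that $w\sim w_{\chi_0}$. By Lemma \ref{eq} and the Cauchy-Schwarz inequality, $\partial_tw=\dv\JJ$ with
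\[
\JJ=\nabla w+\lambda_\chi^{-1}\nabla w_{\chi^\sharp-\chi}+\mathbf b,\qquad|\mathbf b|\le2\theta\rho w+\mathbf b_1,\qquad\iint\frac{\mathbf b_1^2}w\le C_\varepsilon\|f\|_1 .
\]
Let $E^2=\iint\psi(w)|\nabla w|^2/w$. Since $|s\psi'|\le\varepsilon\psi$, the spectral gap applied to $\sqrt{w\psi(w)}$ gives
\begin{align}\label{sg}
4\rho^2\iint w\psi(w)\le(1+\varepsilon)^2E^2 .
\end{align}

Define $\Phi$ by $\Phi''=-\psi(s)/s$ and $\Phi(0)=\Phi'(\infty)=0$. Then $0\le\Phi(s)\le\pi s/\varepsilon$ and
\[
\frac d{dt}\int\Phi(w)=\int\frac{\psi(w)}w\,\nabla w\cdot\JJ .
\]
The integration by parts is justified because $\JJ$ and $|\nabla w||\JJ|/w$ are integrable. Integrate in time and use \eqref{bern} and \eqref{sg}:
\[
E^2\le C_\varepsilon\|f\|_1+E\big(C\varepsilon\mathcal N+C_\varepsilon\|f\|_1^{1/2}\big)+\theta(1+\varepsilon)E^2 .
\]
As $\theta<1$ is absolute, we get $E\le C\varepsilon\mathcal N+C_\varepsilon\|f\|_1^{1/2}$ for small $\varepsilon$.

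Every profile of norm at most $1$ is the difference of two admissible ones. Hence $\mathcal N\le C\varepsilon\mathcal N+C_\varepsilon\|f\|_1^{1/2}$. We now fix $\varepsilon$ so that $C\varepsilon\le1/2$, and obtain $\mathcal N^2\le C\|f\|_1$. Taking $\chi=\chi_0$, we deduce \eqref{energy} from \eqref{sg} and $\psi(s)/s\ge(1+s)^{-2}$. \cqfd

\subsection{Estimates in local charts}\label{S45}

From now on $w=w_{\chi_0}$. Fix $t_0>0$ and an integer $K$. For $0\le k<K$ put
\[
\delta_k=\min(t_k,\rho^{-2}),\qquad t_{k+1}=t_k+\delta_k,\qquad I_k=[t_k,t_{k+1}] .
\]
For $x\in X$ and $v\in T_xX\simeq\R^n$, define
\[
\Xi_{x,k}(v)=\exp_x\frac{\varsigma v}{L},\qquad\varsigma=c_4\sqrt{\delta_k},\qquad L=\sqrt{1+\kappa\varsigma^2|v|^2}.
\]
By \eqref{gap}, $\kappa\varsigma^2\le1/n$ if $c_4$ is small.

\begin{lem}\label{chart}
If $c_4$ is a small absolute constant, then $\ln w(t,\Xi_{x,k}(\cdot))$ satisfies \eqref{three} for $t\in I_k$.
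\end{lem}

{\bf Proof.} On the ball of radius $\kappa^{-1/2}$ in $T_xX$, we have
\begin{align}\label{exp}
\|d\exp\|\le C,\qquad\|(d\exp)^{-1}\|\le1,\qquad\|\nabla d\exp\|\le C\sqrt\kappa .
\end{align}
The first two bounds are Rauch's theorem. For the third, differentiate the Jacobi equation along $s\mapsto\exp(sH)$, $0\le s\le1$, with respect to $H$ in a unit direction. Since the curvature tensor is parallel, we get a Jacobi equation with zero initial data and source $O(\kappa|H|)$. Gronwall's lemma gives the bound.

The curve $s\mapsto\Xi_{x,k}(v+sh)$ therefore has speed at most $C\varsigma|h|$ and acceleration at most $C\sqrt\kappa\varsigma^2|h|^2$. By Hessian comparison, both $\nabla^2\xi$ and $\sqrt\kappa|\nabla\xi|$ are bounded above by
\[
\frac{2+\sqrt\kappa u_*}\tau\le C\Big(\frac1\tau+\rho^2\Big)\le\frac C{\delta_k}.
\]
Here we used \eqref{gap} and $\beta\le\sqrt{n/\tau}+2\rho$, which follows from \eqref{vol}. Along the curve, then, $\ddot\xi\le Cc_4^2|h|^2\le|h|^2/2$.

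By \eqref{bern}, $g=e^{-\xi}\chi_0$ satisfies $g''\ge0$ and $-2g\le g'\le0$. So the restriction $y(s)$ of $w$ to the curve satisfies $y''+|h|^2y\ge0$. Testing on $[-1,1]$ against $\sin(|h|(1-|s|))$ gives $2y(0)\cos|h|\le y(1)+y(-1)$. Since $-\ln\cos|h|\le|h|^2$ for $|h|\le1$, the lemma follows. \cqfd

For $z$ on $[t_0,t_K]\times X$ with $\partial_tz=\dv\XX$, put
\[
\|z\|_*^2=\sup_t\|z_t\|_2^2+\iint\big(|\nabla z|^2+|\XX|^2\big).
\]
For $0\le t\le1$, let $z_{x,k}(t,v)=z(t_k+\delta_kt,\Xi_{x,k}(v))$. Let $\bar z_k(x)$ be its mean for $dt\,d\gamma$.

\begin{lem}\label{transfer}
We have
\[
\sum_k\int_X[z_{x,k}]^2\,dx+\Big\|\max_k|\bar z_k|\Big\|_2^2\le C\|z\|_*^2 .
\]
\end{lem}

{\bf Proof.} By change of variables, $\partial_tz_{x,k}=\dv_\gamma\tilde\XX+\tilde e$, where
\[
\tilde\XX=\delta_k(d\Xi)^{-1}\XX,\qquad\tilde e=\tilde\XX\cdot(v+\nabla\ln\det d\Xi).
\]
The map $v\mapsto\varsigma v/L$ has Jacobian $\varsigma^nL^{-n-2}$. Its singular values are $\varsigma L^{-3}$ in the radial direction and $\varsigma L^{-1}$ in the others. The Jacobian of $\exp$ is $\prod(\sinh\alpha(H)/\alpha(H))^{m_\alpha}$, whose logarithmic gradient is at most $\kappa|H|$ by \eqref{roots}. With $u=d(x,\cdot)$, the Gauss lemma and \eqref{exp} give
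\[
|\nabla z_{x,k}|\le C\sqrt{\delta_k}\,|\nabla z|,\qquad|\tilde\XX|\le C\sqrt{\delta_k}\,L^3|\XX|,
\]
\[
|\tilde e|\le C\sqrt{\delta_k}\,L^3|v|\big(|\XX\cdot\nabla u|+|\XX|/n\big).
\]
For fixed $|v|$, the map $(x,v/|v|)\mapsto(\Xi_{x,k}(v),\nabla u)$ is the geodesic flow at a fixed time. It preserves Liouville measure. So $|\XX\cdot\nabla u|^2$ integrates to $\|\XX\|_2^2/n$. Since $\int L^6(1+|v|^2/n)\,d\gamma\le C$, the first sum is at most $C\|z\|_*^2$.

Let $z_k$ be the average of $z_t$ over $I_k$. Integrating along geodesics in the same way gives
\[
\sum_k\|\bar z_k-z_k\|_2^2\le C\sum_k\delta_k\|\nabla z_k\|_2^2\le C\|z\|_*^2 .
\]
It remains to bound $\max|z_k|$. If $\delta_k=\rho^{-2}$, then $\|z_k\|_2^2\le\delta_k\|\nabla z_k\|_2^2$, which is summable. The other indices form an interval $0\le k\le k_*$ on which $\delta_k$ doubles at each step.

For these, put $P_k=e^{\delta_k\Delta}$. Then $\sum\|z_k-P_kz_k\|_2^2\le C\|z\|_*^2$. For $j<k_*$, the equation for $z$ and the spectral theorem give
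\[
g_j:=P_jz_j-P_{j+1}z_{j+1}=P_j\big[z_j-z_{j+1}+(1-P_j)z_{j+1}\big]=(-\delta_j\Delta)^{1/2}P_ja_j,
\]
with $\sum\|a_j\|_2^2\le C\|z\|_*^2$. Hence $g=\sum g_j$ satisfies $\|g\|_2\le C\|z\|_*$. Moreover, $\|(1-P_k)g_j\|_2$ for $j\ge k$, and $\|P_kg_j\|_2$ for $j<k$, are at most $C2^{-|j-k|/2}\|a_j\|_2$. Therefore
\[
\sum_{k\le k_*}\|P_kz_k-P_{k_*}z_{k_*}-P_kg\|_2^2\le C\|z\|_*^2 .
\]
We conclude by Stein's inequality $\|\sup_s|e^{s\Delta}g|\|_2\le C\|g\|_2$ \cite{S70}. \cqfd

\subsection{Proof of Theorem \ref{TH}}\label{S46}

Put $\phi=w/(1+w)$. By Proposition \ref{en}, $(\partial_t-\Delta)\phi=\dv\XX+\mu$, where
\[
\XX=\frac{\JJ-\nabla w}{(1+w)^2},\qquad\mu=\frac{2\,\nabla w\cdot\JJ}{(1+w)^3},\qquad\|\XX\|_2^2+\|\mu\|_1\le C\|f\|_1 .
\]
Also $\mu\in L^2$, because $\nabla w$ is bounded and $\JJ\in L^2$ on $[t_0,t_K]\times X$. Solve
\[
(\partial_t-\Delta)z^1=\dv\XX,\quad z^1_{t_0}=0;\qquad(\partial_t-\Delta)\Psi=|\mu|,\quad\Psi_{t_0}=\phi_{t_0}.
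\]
Then $\phi\le z^1+\Psi$ and $\|z^1\|_*^2\le C\|f\|_1$.

The function $\Psi_1=\min(\Psi,1)$ is a supersolution of the heat equation. Testing the equation for $\Psi$ with $\Psi_1$ gives
\[
\sup_t\|\Psi_1\|_2^2+\iint|\nabla\Psi_1|^2\le C\|f\|_1 .
\]
Following Pierre \cite{Pi}, solve the backward equation
\[
(-\partial_t-\Delta)z^2=-2\Delta\Psi_1,\qquad z^2=\Psi_1\ \text{ at }t=t_K .
\]
Then $\|z^2\|_*^2\le C\|f\|_1$. Since $(-\partial_t-\Delta)(z^2-\Psi_1)=(\partial_t-\Delta)\Psi_1\ge0$, we have $z^2\ge\Psi_1$. Where $w>1$ we have $\phi>1/2$, and hence $\max(4z^1,4z^2)\ge1$.

By Lemma \ref{transfer}, outside a set $\mathcal E\subset X$ of measure at most $C\|f\|_1$, we have $4\bar z^i_k(x)\le1/2$ for all $i$ and $k$. By Lemma \ref{chart}, Proposition \ref{KEY} applies for almost every $x\notin\mathcal E$ and every $k$. The conclusion of that proposition concerns the points $\Xi_{x,k}(v)$, so we must also control the charts centered in $\mathcal E$.

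Let $\mathcal K_kg(x)=\int g(\Xi_{x,k}(v))\,d\gamma(v)$. This is a symmetric Markov operator, by invariance of Liouville measure, and $\bar z_k^i=\mathcal K_kz_k^i$. Let $\mathcal E_k$ be the set of $x$ for which $4\bar z_k^i(x)>1/2$ for some $i$, and put $q_k=|\bar z_k^1|+|\bar z_k^2|$. The proof of Lemma \ref{transfer} gives $\|\mathcal K_kg-g\|_2\le C\sqrt{\delta_k}\|\nabla g\|_2$. Applying this to $z_k^i$ and $|z_k^i|$, we get
\[
\sum_k\big\|\mathcal K_kq_k-|z_k^1|-|z_k^2|\big\|_2^2\le C\|f\|_1 .
\]
So $\|\max_k\mathcal K_kq_k\|_2^2\le C\|f\|_1$. Since $\one_{\mathcal E_k}\le8q_k$, the set
\[
\mathcal E'=\Big\{\max_k\mathcal K_k\one_{\mathcal E_k}>1/2\Big\}
\]
has measure at most $C\|f\|_1$.

Let $O_k=\{\sup_{t\in I_k}w>e^2\}$. For almost every $x\notin\mathcal E_k$, Proposition \ref{KEY} gives $\mathcal K_k\one_{O_k}(x)\le C\sum_i[z^i_{x,k}]^2$. By symmetry of $\mathcal K_k$,
\[
\frac12|O_k\setminus\mathcal E'|\le\int_{O_k}\mathcal K_k\one_{X\setminus\mathcal E_k}=\int_{X\setminus\mathcal E_k}\mathcal K_k\one_{O_k}\le C\sum_i\int_X[z^i_{x,k}]^2\,dx .
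\]
Summing over $k$ and using Lemma \ref{transfer}, we obtain
\[
\Big|\Big\{\sup_{t_0\le t\le t_K}w>e^2\Big\}\Big|\le C\|f\|_1 .
\]
Let $K\to\infty$ and $t_0\to0$. By Lemma \ref{eq}, $Mf\le C\sup_tw$. Homogeneity and approximation in $L^1$ now give \eqref{main}. \cqfd

\section{The case of $\R^n$ and of harmonic $AN$ groups}\label{S5}

\begin{theo}
Inequality \eqref{main} holds with an absolute constant on $\R^n$ and on all harmonic $AN$ groups.
\end{theo}

{\bf Proof.} On $\R^n$, take $\kappa=\rho=0$, $D=0$ and $u_*=\infty$ in Section \ref{S4}. Then $\nu=n$, and Lemma \ref{eq} holds with $b=0$. The charts are affine and $\nabla^2\xi=\tau^{-1}\mathrm{Id}$, which gives Lemma \ref{chart}. The rest is unchanged, and bounded $n$ is covered by the classical theorem.

Now let $X$ be a harmonic $AN$ group of dimension $n=2k+m+1$, where the center of $N$ has dimension $m$. It is a homogeneous Hadamard manifold with Ricci curvature $-(m+k/2)$ and spectral gap $(k+m)^2/4$. Its polar density is a multiple of $(\sinh\frac u2)^{2k}(\sinh u)^m$; see \cite{ADY,BTV}. These are the formulas of Section \ref{S4} in rank one, for the roots $1/2$ and $1$ with multiplicities $2k$ and $m$. In particular we may take $Y_r=0$.

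The only other use of symmetry was in the last bound of \eqref{exp}. If the curvature tensor $\mathrm{Rm}$ is not parallel, the source there has an extra term $O(\|\nabla\mathrm{Rm}\|\,|H|^2)$. The Lie bracket of $AN$ has operator norm at most $C$. So the Koszul formula gives $\|\nabla\mathrm{Rm}\|\le C\le C\kappa^{3/2}$, and \eqref{exp} still holds. Finally, there are finitely many such groups in each dimension, and $M$ is of weak type $(1,1)$ on each of them \cite{ADY}. \cqfd

\end{document}
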